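# Uniqueness of the giant cluster on finite transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Alon, Benjamini and Stacey that percolation on bounded-degree transitive graphs with $n$ vertices and diameter $o(n/\log n)$ has at most one giant cluster, uniformly in the parameter. We also identify the density of the giant, and show that above criticality all other clusters have polylogarithmic size. The main tool is a quantitative Grimmett–Marstrand theorem for finite transitive graphs. At the critical point, we combine it with the recent theorem that critical percolation on an infinite transitive graph with $p_c<1$ has no infinite cluster.

## 1 Introduction

### 1.1 Giant clusters

Let $G$ be a finite, connected, vertex-transitive graph with $n$ vertices and diameter $D$. We call $w:=n/D$ its *width*. Write $L_1(p)\ge L_2(p)$ for the sizes of the two largest clusters of bond percolation on $G$ (see §2 for definitions). The following conjecture was made in [ABS04].

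**Conjecture 1.** *Consider a sequence of such graphs with bounded degrees, $n\to\infty$ and*
$$D=o(n/\log n).\tag{$\star$}$$
*Then $\sup_p\mathbb P[L_2(p)\ge an]\to0$ for every $a>0$.*

The conjecture was proved for expanders in [ABS04]. Easo and Hutchcroft [EH24] proved uniqueness when the parameter stays a fixed factor above the threshold at which a giant first appears. What remains is the behaviour at the threshold, where two different things could go wrong.

*Example 1.* Take the torus $(\mathbb Z/L\mathbb Z)^3$. If $\mathbb Z^3$ had an infinite cluster at $p_c$, the torus would contain a positive density of large clusters at $p_c$, and nothing obvious would force them to be connected. This obstruction was recently removed, for all infinite transitive graphs with $p_c<1$, in [OAI26].

*Example 2.* Take the torus $\mathbb Z/L\mathbb Z\times\mathbb Z/k\mathbb Z$ with $k$ of order $\log L$. It looks locally like $\mathbb Z^2$, but the giant appears only at some $p>1/2$. At that point a few closed cuts split the torus into several giant pieces. This is the standard example showing that $(\star)$ cannot be relaxed.

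So one has to show that under $(\star)$ the giant appears at the critical point of the local limit. Building on the locality theorem of [EH23], Easo [Eas24] proved this except for graphs that are very close to a circle after rescaling. Together with [EH24] and [OAI26], his theorem gives Conjecture 1 for the sequences it covers. It leaves out long thin graphs, such as those of polylogarithmic width, and these are the graphs for which the precise form of $(\star)$ matters.

We treat all sequences at once, without using [EH23, EH24, Eas24]. The geometry enters through the profile
$$\Phi(m):=\min\{|\partial A|:\ m\le|A|\le n-m\},$$
where $\partial A$ is the edge boundary of the vertex set $A$. Let $V(R)$ be the number of vertices in a ball of radius $R$.

**Proposition 1.** *There are an absolute constant $\alpha>0$ and a constant $c_0>0$, depending only on the degree, such that*
$$V(R)\ge c_0R\min(R^{2\alpha},w)\quad\text{for }1\le R\le D,\qquad \Phi(m)\ge c_0\min(m^\alpha,w)\quad\text{for }m\ge1.$$

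Sharper statements of this kind are known [DM11, TT21]. We give an elementary proof in §7.

### 1.2 The two largest clusters

Our main result is Conjecture 1, with the supremum inside the probability. All parameters are coupled in the standard way.

**Theorem 2.** *Along any sequence of finite connected transitive graphs with bounded degrees, $n\to\infty$ and $(\star)$,*
$$\sup_{p\in[0,1]}L_2(p)/n\longrightarrow0\quad\text{in probability.}$$

After passing to a subsequence, the graphs converge locally to an infinite transitive graph $G_\infty$. Let $\theta_\infty(p)$ be its percolation probability and $p_c$ its critical point.

**Theorem 3.** *Assume in addition that the sequence converges locally to $G_\infty$. Then*
$$\sup_{p\in[0,1]}|L_1(p)/n-\theta_\infty(p)|\longrightarrow0\quad\text{in probability.}$$
*Moreover, there is an absolute constant $A$ such that $\mathbb P[L_2(p)\le(\log n)^A]\to1$ for every $p>p_c$.*

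The preprint [OAI26] is used only to know that $\theta_\infty(p_c)=0$. The convergence of $L_1(p)/n$ and $L_2(p)/n$ at each $p\neq p_c$, the polylogarithmic bound, and Theorems 4 and 10 below do not depend on it.

### 1.3 A quantitative Grimmett–Marstrand theorem for finite graphs

Both theorems follow from a finite-size criterion. Let $\theta(p,m)$ be the probability that the cluster of a given vertex of $G$ has at least $m$ vertices.

**Theorem 4.** *For every $d\ge2$ and $\varepsilon\in(0,1/4)$ there are $m_0$ and $C$ with the following property. Let $G$ have degree $d$ and width $w\ge C\log n$. Let $p\in[\varepsilon,1-2\varepsilon]$ satisfy $\theta(p,m_0)\ge\varepsilon$. Then, with probability at least $1-n^{-1/2}$,*
$$L_1(p+\varepsilon)\ge(\theta(p,m_0)-\varepsilon)\,n\qquad\text{and}\qquad\Phi\big(L_2(p+\varepsilon)\big)\le C\log n.$$

The strategy comes from the work of Duminil-Copin, Kozma and Tassion [DKT19] on the correlation length in $\mathbb Z^d$. They make the Grimmett–Marstrand theorem [GM90] quantitative as follows. A two-arm estimate shows that influences are small. A sharp threshold inequality then makes a connection fail with probability exponentially small in $1/\eta$. This is enough for a sprinkling of size $\eta$ to glue explored clusters. For us, the point is that the cost of this argument is explicit, so it can be paid at infinitely many scales. There are three steps.

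**Step 1** (§3). If clusters of size $m$ have positive density, then after sprinkling, a ball whose size depends only on $\eta$ meets a cluster of comparable size with very high probability. This is the sharp threshold step of [DKT19]. As in [EH23], the two-arm input is Hutchcroft's inequality [Hut20].

**Step 2** (§4). Any large set touches large clusters along order $\Phi(m)$ edges, provided there is a large cluster somewhere outside it. The exploration and the argument that boosts its probability are those of Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST26], who work with the infinite cluster of an infinite graph. We replace infinity by clusters of size $m$, start from one such cluster, and keep track of the constants. Unlike [DKT19] we use seeds, since our graphs may be locally tree-like.

**Step 3** (§5). By Step 2, large clusters merge at a rate of order $\Phi(m)$. Counting merges under sprinkling is an idea from [BT17]. A small sprinkling therefore takes us from size $m$ to size $\exp(m^c)$, and we iterate until $\Phi(m)\gg\log n$. One more application joins all large clusters. This last application is where $(\star)$ is needed.

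The theorems are proved in §6. In §8 we show that width of order $\log n$ is enough to produce a giant at some $p<1$.

## 2 Preliminaries

Let $G=(\mathcal V,\mathcal E)$ have degree $d$, and fix a vertex $o$. The ball of radius $R$ around $x$ is $B_R(x)$. For $S\subset\mathcal V$, we write $G\setminus S$ for the graph induced on $\mathcal V\setminus S$. The function $\Phi$ is non-decreasing, and a minimum over the empty set is $+\infty$. By definition, removing fewer than $\Phi(m)$ edges cannot separate two disjoint sets that each have at least $m$ vertices.

Give the edges independent uniform labels in $[0,1]$, and let $\omega_p$ be the set of edges with label at most $p$. These edges are called open. The law of $\omega_p$ is $\mathbb P_p$, and $\mathcal C_x$ is the cluster of $x$.

Fix $\kappa\in(0,1/4)$. In §§3–5, constants $c,C$ depend only on $d$ and $\kappa$, and $\eta>0$ is smaller than a sufficiently small $\eta_0(d,\kappa)$. Set
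$$\delta:=\exp(-\eta^{-2}),\qquad\beta:=\exp\exp(2\eta^{-2}),\qquad Q=Q(\eta):=\exp\exp\exp(\eta^{-3}).$$
When $n\ge\beta$, let $r$ be the least radius with $V(r)\ge\beta$. Then $V(r)\le(d+1)\beta$.

**Definition.** The pair $(p,m)$ is *$\eta$-good* if $n\ge\beta$, $1\le m\le n/3$, and
$$\mathbb P_p[B_r(o)\text{ meets a cluster with at least }m\text{ vertices}]\ge1-\delta.$$

Besides the Harris inequality, we use the following results.

**(A) Two-arm bound** [Hut20]. For $p\in[\kappa,1-\kappa]$, any edge $uv$ and any $j\ge1$,
$$\mathbb P_p[\mathcal C_u\ne\mathcal C_v,\ |\mathcal C_u|\ge j,\ |\mathcal C_v|\ge j]\le Cj^{-1/2}.$$
This is the two-ghost inequality, which descends from [AKN87]. It holds on all unimodular transitive graphs, and so on finite ones.

**(B) Talagrand's inequality** [Tal94]. Let $\nabla_ef$ be the change in $f$ when $e$ is switched from closed to open. For $p\in[\kappa,1-\kappa]$,
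$$\operatorname{Var}_pf\le C\sum_e\frac{\|\nabla_ef\|_2^2}{1+\log(\|\nabla_ef\|_2/\|\nabla_ef\|_1)}.$$
Suppose that $f$ is increasing with values in $[0,1]$, and put $I_e=\mathbb E_p\nabla_ef$. Then $\|\nabla_ef\|_2^2\le I_e$, and the summand is increasing in $\|\nabla_ef\|_2$. Hence
$$\operatorname{Var}_pf\le\frac{C}{\log(1/\max_eI_e)}\,\frac{d}{dp}\mathbb E_pf.\tag{1}$$

**(C) Infinite transitive graphs.** If the volume growth is superlinear, then $p_c<1$ [DGRSY20]. The function $\theta_\infty$ is continuous on $(p_c,1]$ [Sch99], and it is always right-continuous. If $p_c<1$, then $\theta_\infty(p_c)=0$ [OAI26].

**(D) Concentration.** Let $H$ be the set of vertices in clusters of size at least $m$. Switching one edge changes $|H|$ by at most $2m$. The bounded differences inequality gives, for $a>0$,
$$\mathbb P_p\big[\,\big||H|-n\theta(p,m)\big|\ge an\big]\le2\exp\big(-a^2n/(dm^2)\big).\tag{2}$$

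## 3 Sharp threshold

This section carries out Step 1.

**Proposition 5.** *Let $\kappa\le p\le1-\kappa-\eta$ and $m\ge Q$. If $\theta(p,m)\ge\kappa$, then $(p+\eta,\kappa m/2)$ is $\eta$-good.*

*Proof.* The hypothesis forces $n\ge m$, so the size conditions in the definition hold. Put $B=B_r(o)$, so that $\beta\le|B|\le m$. Consider the increasing function
$$f:=\frac1{|B|}\sum_{x\in B}\min(1,|\mathcal C_x|/m).$$
Let $e=uv$, and compute clusters with $e$ closed. If $\mathcal C_u=\mathcal C_v$, then $\nabla_ef=0$. Otherwise, opening $e$ raises the term of each $x\in\mathcal C_u$ by at most $\min(1,|\mathcal C_v|/m)$, and symmetrically for $x\in\mathcal C_v$. Thus
$$\nabla_ef\le2\min(1,|\mathcal C_u|/\beta)\min(1,|\mathcal C_v|/\beta).$$
This is at most $2\beta^{-1/2}$ unless both clusters have at least $\sqrt\beta$ vertices. By (A), $I_e\le C\beta^{-1/4}$ at every parameter in $[p,p+\eta]$.

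Integrating (1) over this interval, we find $s\in[p,p+\eta]$ with $\operatorname{Var}_sf\le C/(\eta\log\beta)$. Since $\mathbb E_sf\ge\kappa$, Chebyshev's inequality gives
$$\mathbb P_s[f<\kappa/2]\le C/(\eta\log\beta)\le\delta.$$
If $f\ge\kappa/2$, then $B$ meets a cluster with at least $\kappa m/2$ vertices. This event is increasing, so the bound also holds at $p+\eta$. ∎

## 4 The sprinkled exploration

Fix an $\eta$-good pair $(p,m)$ with $\kappa\le p\le1-\kappa-3\eta$, and assume that
$$\lambda:=\Phi(m)/Q\ge1.$$
A vertex set is *heavy* if it has at least $m$ vertices and is connected by edges of $\omega_p$ that lie inside it.

Let $S$ be a non-empty set and let $y\notin S$. Let $Y$ be the event that $y$ belongs to a heavy set disjoint from $S$. Let $\Psi(S)$ be the number of edges of $\partial S$ whose outer endpoint is joined to a heavy set of $G\setminus S$ by an $\omega_{p+3\eta}$-open path in $G\setminus S$. Both $Y$ and $\Psi(S)$ depend only on the labels in $G\setminus S$.

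**Proposition 6.** *(i) Let $q\in[p+3\eta,1-\kappa]$, and let $\mathcal U$ be the union of the $\omega_q$-clusters that meet $S$. Then*
$$\mathbb P[Y,\ |\mathcal U|\ge m,\ \mathcal U\setminus S\text{ contains no heavy set}]\le e^{-\lambda}.$$
*(ii) If $|S|\ge m$, then $\mathbb P[Y,\ \Psi(S)<2\lambda/\eta]\le e^{-\lambda}$.*

We may realise the pair $(\omega_p,\omega_q)$ as $(\omega,\ \omega\cup\xi\cup\zeta\cup\chi)$, where the four configurations are independent percolations. Here $\omega$ has parameter $p$, both $\xi$ and $\zeta$ have parameter $\eta$, and $\chi$ has parameter at least $\eta$. Write $\omega'=\omega\cup\xi\cup\zeta$, and set
$$b:=V(r+1),\qquad\ell:=\lceil\eta^{-db-1}\rceil,\qquad t:=\Big\lfloor\frac{\Phi(m)}{2db^2\ell}\Big\rfloor.$$
Since $b\le(d+1)^2\beta$, we have $4db^2\ell\le\sqrt Q$. Therefore
$$t\ge\lambda\sqrt Q.\tag{3}$$

### 4.1 Creating contacts one at a time

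**Lemma 7.** *Let $U$ and $K_0$ be disjoint sets, each with at least $m$ vertices. There is an event of probability at least $(1-\eta/4)^t$ such that:*

- *it depends only on $\omega$ in $G\setminus(U\cup K_0)$ and on $\xi,\zeta$ in $G\setminus U$;*
- *when it occurs, at least $t$ edges of $\partial U$ have their outer endpoint joined, by an $\omega'$-open path in $G\setminus U$, to $K_0$ or to a heavy set of $G\setminus U$.*

*Proof.* We grow a set $K\supset K_0$, disjoint from $U$, in rounds. Every vertex of $K$ will be joined to $K_0$ or to a heavy set in the required way. We stop as soon as $t$ edges join $U$ to $K$.

We also keep a list $Z$ of centres of inspected balls. At the start of each round, $\omega$ has been revealed only on edges touching $K$, $\xi$ only on edges inside $K$, and $\zeta$ only on the inspected balls.

*Two events.* For $B\subset\mathcal V\setminus U$, let $\Gamma(B)$ be the union of the clusters of $G\setminus(U\cup K)$ that meet $B$. Under $\mathbb P_p$, with $K$ regarded as fixed, define the increasing events

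- $E_U(B)$: some vertex of $\Gamma(B)$ has a neighbour in $U$;
- $E_K(B)$: $B$ meets $K$, or $\Gamma(B)$ contains a heavy set, or an edge between $\Gamma(B)$ and $K$ is open.

Both events increase with $B$. Write $B'_R(v)$ for balls in the graph $G\setminus U$. We claim that for every $v\notin U$, the ball $B=B'_r(v)$ satisfies
$$\mathbb P_p[E_U(B)\cup E_K(B)]\ge1-\delta.$$

If $B_r(v)$ meets $U\cup K$, then $B$ contains a vertex of $K$ or a neighbour of $U$, so one of the two events is certain. Otherwise $B=B_r(v)$, and with probability at least $1-\delta$ it meets a cluster of $G$ of size at least $m$. If this cluster avoids $U\cup K$, it is a heavy subset of $\Gamma(B)$. If it does not, follow an open path from $B$ until it first enters $U\cup K$; this produces one of the two events. The claim follows.

By the Harris inequality, one of $E_U(B)$ and $E_K(B)$ has probability at least $1-\sqrt\delta$.

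*Choosing a ball.* Suppose that $|Z|\le t\ell$ and that fewer than $t$ edges join $U$ to $K$. Delete these edges. Delete also every edge with an endpoint within distance $2r+2$ of $Z$. Since $V(2r+2)\le b^2$, fewer than $t+db^2t\ell\le\Phi(m)$ edges have been deleted. So a path from $U$ to $K$ remains. Take a shortest one, $v_0,v_1,\dots,v_j$, and note that $j\ge2$.

The events $E_U(B'_r(v_1))$ and $E_K(B'_r(v_j))$ are certain. Let $i\in\{1,\dots,j\}$ be the largest index for which $\mathbb P_p[E_U(B'_r(v_i))]\ge1-\sqrt\delta$. The ball $B=B'_{r+1}(v_i)$ contains $B'_r(v_i)$, and it contains $B'_r(v_{i+1})$ if $i<j$. Hence
$$\mathbb P_p[E_U(B)]\ge1-\sqrt\delta\qquad\text{and}\qquad\mathbb P_p[E_K(B)]\ge1-\sqrt\delta.\tag{4}$$
Moreover, $B$ is disjoint from all the balls inspected so far.

*One round.* Choose such a ball by a fixed rule, add its centre to $Z$, and reveal $\zeta$ on it. Call it a *seed* if all its edges are $\zeta$-open. Repeat this until a seed is found, making at most $\ell$ attempts. The probability of finding none is at most $(1-\eta^{db})^\ell\le e^{-1/\eta}$.

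Given a seed $B$, explore $\Gamma(B)$ in $\omega$. Then reveal $\xi$ on the edges between $\Gamma(B)$ and $K$, and let $J$ be the number of these edges. None of this information has been revealed before. The round *succeeds* if $E_U(B)$ occurs and at least one of the following holds:

- $B$ meets $K$;
- $\Gamma(B)$ contains a heavy set;
- one of the $J$ edges is $\xi$-open.

Suppose that $B$ misses $K$, and let $F$ be the event that $\Gamma(B)$ contains no heavy set. By (4),
$$\mathbb E[(1-p)^J\mathbf 1_F]\le\sqrt\delta.$$
With $\nu=\eta/\log(1/\kappa)\le1$, we have $1-\eta\le(1-p)^\nu$. Jensen's inequality then gives
$$\mathbb E[(1-\eta)^J\mathbf 1_F]\le\delta^{\nu/2}=e^{-c/\eta}.$$
So, conditionally on the past, the round fails with probability at most
$$e^{-1/\eta}+\sqrt\delta+e^{-c/\eta}\le\eta/4.$$

After a success, replace $K$ by $K\cup\Gamma(B)$. The seed is connected in $\zeta$, so the new vertices are joined to the old set $K$ or to a heavy set. The description of the revealed edges remains valid. The number of edges between $U$ and $K$ has increased, because $E_U(B)$ occurred. Hence at most $t$ successful rounds are needed, and in particular $|Z|$ never exceeds $t\ell$. ∎

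### 4.2 From a small probability to a large one

*Proof of Proposition 6.* Let $F$ be the event in (i). Let $\mathcal K$ be the set of vertices joined to a heavy set of $G\setminus S$ by an $\omega'$-open path in $G\setminus S$. Define
$$E:=\{\mathcal U\cap\mathcal K=\emptyset\}\cap\{\text{at least }t\text{ edges join }\mathcal U\text{ to }\mathcal K\}.$$
We bound $\mathbb P[E]$ from both sides.

For the upper bound, condition on $\omega'$, which determines $\mathcal K$. Condition also on $\chi$ on the edges with no endpoint in $\mathcal K$. This determines the set $\mathcal U_0$ of vertices joined to $S$ by $\omega_q$-open paths avoiding $\mathcal K$. On $E$ we have $\mathcal U=\mathcal U_0$, and all of the at least $t$ edges between $\mathcal U_0$ and $\mathcal K$ are $\chi$-closed. So $\mathbb P[E]\le(1-\eta)^t$.

For the lower bound, split $F$ according to the value $U$ of $\mathcal U$ and the value $K_0$ of the $\omega$-cluster of $y$ in $G\setminus S$. On $F$, these two sets are disjoint and have at least $m$ vertices each, and $\mathcal U\cap\mathcal K=\emptyset$. Each piece of $F$ depends only on $\omega$ on the edges touching $U\cup K_0$, and on the other three configurations on the edges touching $U$. It is therefore independent of the event in Lemma 7. When both occur, so does $E$. Thus $\mathbb P[E]\ge(1-\eta/4)^t\,\mathbb P[F]$, and
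$$\mathbb P[F]\le\Big(\frac{1-\eta}{1-\eta/4}\Big)^t\le e^{-\eta t/2}.\tag{5}$$
By (3), this proves (i).

For (ii), take $q=p+3\eta$ and condition on the labels in $G\setminus S$. The edges counted by $\Psi(S)$ are all $\omega_q$-closed with probability at least $\kappa^{\Psi(S)}$. In that case $\mathcal U\setminus S$ contains no heavy set. Also $|\mathcal U|\ge|S|\ge m$. So (5) and (3) give
$$\mathbb P[Y,\ \Psi(S)<2\lambda/\eta]\le\kappa^{-2\lambda/\eta}e^{-\eta t/2}\le e^{-\lambda}.\qquad∎$$

## 5 Coalescence

Given $(p,m)$, let $H$ be the set of vertices whose $\omega_p$-cluster has at least $m$ vertices. For $s\ge p$, let $N_s$ be the number of $\omega_s$-clusters that meet $H$. Set
$$g(s):=\mathbb E\big[(N_s-1)|H|\big].$$
The random variable inside the expectation is non-negative and non-increasing in $s$.

**Proposition 8.** *Let $(p,m)$ be $\eta$-good, with $p\ge\kappa$ and $p+4\eta\le q\le1-\kappa$. Put $\lambda=\Phi(m)/Q$. Then*

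*(a) $g(q)\le3n^2e^{-\lambda}$;*

*(b) $\mathbb P[H\neq\emptyset\text{ and some }\omega_q\text{-cluster of size at least }m\text{ misses }H]\le3n^2e^{-\lambda}$.*

*Proof.* Both bounds are trivial if $\lambda<1$, so assume that $\lambda\ge1$. For (b), apply Proposition 6(i) with $S=\{x\}$, and sum over all pairs $x\ne y$.

For (a), fix $s\in[p+3\eta,1)$. Call an $\omega_s$-cluster *counted* if it meets $H$. Let $J_s$ be the number of edges that join two distinct counted clusters. The number $N_s$ drops by one when such an edge opens, and it does not change otherwise. A closed edge opens at rate $1/(1-s)$. Hence
$$-g'(s)=\frac{\mathbb E[J_s|H|]}{1-s}.$$

Call a counted cluster $S$ *poor* if $\Psi(S)<2\lambda/\eta$. Every edge counted by $\Psi(S)$ joins $S$ to another counted cluster. So, if there are $P$ poor clusters, then $J_s\ge(\lambda/\eta)(N_s-P)$. Since the poor clusters are disjoint,
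$$\sum_{S\text{ poor}}|H\setminus S|\ge(P-1)|H|.$$
It follows that
$$J_s|H|\ge\frac\lambda\eta\Big((N_s-1)|H|-\sum_{S\text{ poor}}|H\setminus S|\Big).$$

Now fix a set $S$. The event that $S$ is a counted cluster depends only on the labels of the edges touching $S$, and it forces $|S|\ge m$. On this event, a vertex $y\notin S$ lies in $H$ exactly when $Y$ occurs. By independence and Proposition 6(ii),
$$\mathbb E\sum_{S\text{ poor}}|H\setminus S|\le\sum_S\mathbb P[S\text{ is a counted cluster}]\cdot ne^{-\lambda}=ne^{-\lambda}\,\mathbb EN_s.$$
We have proved that
$$-(1-s)\,g'(s)\ge\frac\lambda\eta\big(g(s)-ne^{-\lambda}\,\mathbb EN_s\big)\qquad\text{for }s\in[p+3\eta,1).\tag{6}$$

Since $g'\le0$ and $N_s\le n$, this gives $g'\le-(\lambda/\eta)(g-n^2e^{-\lambda})$. Also $g\le n^2$. Integrating over $[p+3\eta,p+4\eta]$, we obtain $g(q)\le g(p+4\eta)\le2n^2e^{-\lambda}$. ∎

We now iterate Propositions 5 and 8. With $\alpha$ and $c_0$ from Proposition 1, set
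$$\gamma:=\alpha/2,\qquad W:=\min(c_0w,(\log n)^2),\qquad M:=W^{1/\gamma}.$$
Thus $M$ is at most a power of $\log n$.

**Lemma 9.** *Let $\varepsilon\in(0,1/4)$ and $\kappa=\varepsilon/2$. There is $m_0=m_0(d,\varepsilon)$ such that the following holds whenever $w$ is large enough in terms of $d$ and $\varepsilon$. We have $\Phi(\kappa M/2)\ge W$. If $p\in[\varepsilon,1-2\varepsilon]$ and $\theta(p,m_0)\ge\varepsilon$, then*
$$\theta(p+\varepsilon/2,M)\ge\theta(p,m_0)-\varepsilon/4.$$

*Proof.* If $m_0$ is large, Proposition 1 gives
$$\Phi(\kappa m/2)\ge m^\gamma\qquad\text{for }m_0\le m\le M.$$
Since $w\le n$, taking $w$ large ensures that $M\ge m_0$ and $n\ge2M^3$. The case $m=M$ is the first assertion.

*One step.* Suppose that $\kappa\le s\le1-\kappa-5\eta$, that $m\ge Q(\eta)$, and that $\theta(s,m)\ge\kappa$. By Proposition 5, the pair $(s+\eta,\kappa m/2)$ is $\eta$-good. Let $H$ be the set attached to this pair, and put $N=N_{s+5\eta}$. Then $\mathbb E|H|\ge n\theta(s,m)$.

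For any $m'$, the number of vertices of $H$ in $\omega_{s+5\eta}$-clusters of size less than $m'$ is at most
$$\min(|H|,m'N)\le\sqrt{m'N|H|}.$$
By Jensen's inequality and Proposition 8(a),
$$\theta(s+5\eta,m')\ge\theta(s,m)-\sqrt{m'\big(3e^{-\Phi(\kappa m/2)/Q(\eta)}+1/n\big)}.\tag{7}$$

*Iteration.* Define $m_{j+1}=\exp(m_j^{\gamma/4})$, and define $\eta_j$ by $Q(\eta_j)=m_j^{\gamma/2}$. If $m_0$ is large, then $m_{j+1}\ge2m_j$. Also
$$\eta_{j+1}^{-3}=\log\log\big(\tfrac\gamma2m_j^{\gamma/4}\big)\ge8\log\log\log(m_j^{\gamma/2})=8\eta_j^{-3}.$$
So we can choose $m_0$ such that every $\eta_j$ is admissible and
$$\sum_j5\eta_j\le\varepsilon/2,\qquad\sum_j1/m_j\le\varepsilon/4.$$

Start from $s=p$. As long as $m_j\le M$, apply (7) with $\eta=\eta_j$, $m=m_j$ and $m'=\min(m_{j+1},M)$. The loss at step $j$ is at most
$$\sqrt{3\exp(m_j^{\gamma/4}-m_j^{\gamma/2})+M/n}\le1/m_j.$$
The total loss is at most $\varepsilon/4$. In particular, the hypothesis $\theta\ge\kappa$ holds at every step. We reach size $M$ at a parameter that is at most $p+\varepsilon/2$. ∎

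## 6 Proofs of Theorems 2, 3 and 4

*Proof of Theorem 4.* Take $\kappa$ and $m_0$ as in Lemma 9. Fix an admissible $\eta\le\varepsilon/10$, and put $p'=p+\varepsilon/2+\eta$. If $C$ is large, then $w$ and $n$ are large and $W\ge4Q\log n$.

By Lemma 9 and Proposition 5, the pair $(p',\kappa M/2)$ is $\eta$-good. Let $m$ be the least positive integer with $\Phi(m)\ge4Q\log n$. Since $\Phi(\kappa M/2)\ge W$, we have $m\le\lceil\kappa M/2\rceil$. So $(p',m)$ is $\eta$-good as well.

Apply Proposition 8 to this pair with $q=p+\varepsilon$, noting that $e^{-\lambda}\le n^{-4}$. Outside an event of probability $6n^{-2}$, either $H$ is empty or both of the following hold:

- $H$ lies in a single $\omega_q$-cluster;
- all other $\omega_q$-clusters have fewer than $m$ vertices.

By Lemma 9 and (2), with probability at least $1-1/n$ we also have
$$|H|\ge(\theta(p,m_0)-\varepsilon/2)\,n\ge\varepsilon n/2.$$
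When all this happens, the cluster containing $H$ is the largest one and $L_2(q)<m$. The latter gives $\Phi(L_2(q))<4Q\log n$. ∎

*Proof of Theorems 2 and 3.* Connected transitive graphs of bounded degree form a compact set in the local topology. It therefore suffices to treat a sequence that converges to some $G_\infty$.

Since $w\to\infty$, Proposition 1 shows that $G_\infty$ has superlinear growth. By (C), $p_c<1$ and $\theta_\infty$ is continuous on $[0,1]$. For fixed $p$ and $m$, the number $\theta(p,m)$ is eventually equal to the corresponding probability in $G_\infty$. That probability decreases to $\theta_\infty(p)$ as $m\to\infty$.

Fix $p$. For each $m$, the sum $L_1(p)+L_2(p)$ is at most $2m$ plus the number of vertices in clusters of size at least $m$. By (2), for every $a>0$,
$$\mathbb P[L_1(p)+L_2(p)\le(\theta_\infty(p)+a)n]\to1.\tag{8}$$

Suppose that $\theta_\infty(p)>0$, and let $a>0$. By continuity, there is $p'<p$ with $\theta_\infty(p')>\max(0,\theta_\infty(p)-a/2)$. Choose $\varepsilon>0$ smaller than each of $1/4$, $a/2$, $p'$, $\theta_\infty(p')$ and $(p-p')/2$. Theorem 4 applies at $p'$ for large $n$, by $(\star)$. Together with monotonicity, it gives
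$$\mathbb P[L_1(p)\ge(\theta_\infty(p)-a)n]\to1.\tag{9}$$
If $\theta_\infty(p)=0$, then (9) is trivial.

By (8) and (9), both $L_1(p)/n$ and $(L_1(p)+L_2(p))/n$ converge in probability to $\theta_\infty(p)$. Both are non-decreasing functions of $p$, and the limit is continuous. Looking at a fine finite grid of parameters shows that both convergences are uniform in $p$. This proves Theorem 2 and the first part of Theorem 3.

Finally, let $p\in(p_c,1)$; the case $p=1$ is trivial. Apply Theorem 4 at $p-\varepsilon$ for a small $\varepsilon$. With probability tending to one, $\Phi(L_2(p))\le C\log n$. Proposition 1 and $(\star)$ then give $L_2(p)\le(\log n)^{2/\alpha}$ for large $n$. ∎

## 7 On Proposition 1

The idea is that a transitive graph whose growth is almost linear at one scale looks like a line at that scale. Geodesics then cannot branch at any larger scale.

*Volume growth.* Put
$$\sigma_j=201^j,\qquad\rho_j=(\sigma_j-1)/2,\qquad u_j=V(\rho_j)/\sigma_j.$$
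Fix $j$ with $\rho_{j+1}\le D/2$. Write $\sigma=\sigma_j$ and $\rho=\rho_j$, so that $\rho_{j+1}=100\sigma+\rho$.

By transitivity, there is a geodesic $(z_i)_{|i|\le100\sigma}$ with $z_0=o$. The 201 balls $B_\rho(z_{i\sigma})$, $|i|\le100$, are disjoint and lie in $B_{\rho_{j+1}}(o)$. Hence $u_{j+1}\ge u_j$. We claim that
$$V(\rho_{j+1})<202\,V(\rho_j)\quad\Longrightarrow\quad u_j\ge w/11.\tag{10}$$

Assume the inequality on the left. There is then no room for a further disjoint ball. So every $x\in B_{100\sigma}(o)$ is at distance less than $\sigma$ from some $z_{i\sigma}$, and we set $\pi(x)=i\sigma$. Then $\pi(o)=0$ and
$$\big|\,|\pi(x)-\pi(y)|-\operatorname{dist}(x,y)\big|\le2\sigma.$$
By transitivity, there is such a chart around every vertex. Put $T=50\sigma$.

Let $x',y'$ be at distance $h\ge T$ from $o$, with $\operatorname{dist}(x',y')\le10\sigma$. Let $x,y$ be at distance $h+T$ from $o$, with $\operatorname{dist}(x,x')=\operatorname{dist}(y,y')=T$. We show that
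$$\operatorname{dist}(x,y)\le10\sigma.\tag{11}$$

Use the chart around $x'$. Let $z$ be the vertex at distance $T$ from $x'$ on a geodesic from $x'$ to $o$. After changing the sign of $\pi$ if necessary, $\pi(z)\in[-52\sigma,-48\sigma]$. Both $x$ and $y$ are within $60\sigma$ of $x'$, and both are at distance at least $100\sigma$ from $z$. So $\pi(x),\pi(y)\ge46\sigma$, whereas $\pi(x'),\pi(y')\le12\sigma$.

Say that $\pi(y)\ge\pi(x)$; the other case is the same with the roles exchanged. Along a geodesic from $y'$ to $y$, the function $\pi$ moves by steps of at most $3\sigma$. So this geodesic contains a vertex $v$ with $|\pi(v)-\pi(x)|\le3\sigma$, and then $\operatorname{dist}(v,x)\le5\sigma$. It follows that $\operatorname{dist}(o,v)\ge h+T-5\sigma$. The distance to $o$ increases at every step of the geodesic, so $\operatorname{dist}(v,y)\le5\sigma$. This proves (11).

The sphere of radius $T$ around $o$ splits, according to the sign of the chart at $o$, into two sets of diameter at most $6\sigma$. Apply (11) repeatedly along geodesics from $o$. We find that each sphere of radius $iT$, $i\ge1$, is a union of two sets of diameter at most $10\sigma$. So $G$ is covered by at most $1+2D/T\le D/(20\sigma)$ balls of radius $60\sigma\le\rho_{j+1}$. Thus
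$$n\le\frac{D}{20\sigma}\cdot202\,V(\rho)\le11Du_j,$$
which proves (10).

Define $\alpha$ by $201^{2\alpha}=202/201$. Since $u_0=1$, induction using (10) gives
$$u_j\ge\min(\sigma_j^{2\alpha},w/11)\qquad\text{whenever }\rho_j\le D/2.$$
Given $1\le R\le D$, take the largest $j$ with $\rho_j\le R/2$. Then $\sigma_j\ge R/201$, and the bound on $V(R)$ follows.

*Isoperimetry.* We use the averaging argument of [CS93]. By taking complements, it is enough to consider a set $A$ with $m\le|A|\le n/2$. Let $R$ be minimal with $V(R)\ge2|A|$. Then $1\le R\le D$ and $V(R)\le2(d+1)|A|$.

Choose $x$ uniformly in $\mathcal V$, then $y$ uniformly in $B_R(x)$, and then a uniform geodesic from $x$ to $y$. Extend the geodesic to $R$ steps by waiting at $y$. The law of this path is invariant under automorphisms, so its position at each time is uniform. If $x\in A$ and $y\notin A$, then one of its first $R$ positions is the inner endpoint of an edge of $\partial A$. Therefore
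$$\frac{|A|}{2n}\le\mathbb P[x\in A,\ y\notin A]\le\frac{R\,|\partial A|}{n}.$$
If $R\le\sqrt m$, this gives $|\partial A|\ge\sqrt m/2$. Otherwise it gives
$$|\partial A|\ge\frac{V(R)}{4(d+1)R}\ge c\min(m^\alpha,w).\qquad∎$$

## 8 Graphs of logarithmic width

When $w$ is only of order $\log n$, Example 2 shows that the threshold need not be local. Benjamini conjectured that it nevertheless stays away from $1$. Hutchcroft and Tointon [HT21] proved this when $w$ is at least a sufficiently large power of $\log n$. For recent work on the related question for infinite graphs, see [HST26]. Inequality (6) gives the statement with the first power.

**Theorem 10.** *For every $d\ge2$, $A>0$ and $a\in(0,1)$ there is $q<1$ such that $\mathbb P[L_1(q)\ge an]\ge a$ for every finite connected transitive graph of degree at most $d$ with $D\le An/\log n$.*

*Proof.* Suppose not. Then there are counterexamples along a sequence of parameters tending to $1$, and necessarily $n\to\infty$. Pass to a subsequence that converges locally to some $G_\infty$. Since $w\to\infty$, we have $p_c<1$, and $\theta_\infty(p)\to1$ as $p\to1$. Choose $\varepsilon\in(0,1/4)$ and $p\in[\varepsilon,1-2\varepsilon]$ with $\theta_\infty(p)>a+\varepsilon$.

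Take $\kappa$, $\eta$ and $p'$ as in the proof of Theorem 4. For large $n$, the pair $(p',\kappa M/2)$ is $\eta$-good, and $\lambda\ge W/Q\ge c\log n$. By Lemma 9 and (2), the associated set $H$ satisfies $|H|\ge(a+\varepsilon/2)n$ with probability at least $1-1/n$. Consequently,
$$n\,\mathbb EN_s\le2n+2g(s)/\varepsilon.$$
For large $n$, inequality (6) becomes
$$-(1-s)\,g'(s)\ge\frac{\lambda}{2\eta}\big(g(s)-4ne^{-\lambda}\big).$$
Integrating from $p'+3\eta\le1-\kappa$ to $q\in(1-\kappa,1)$ gives
$$g(q)\le4ne^{-\lambda}+n^2\Big(\frac{1-q}{\kappa}\Big)^{\lambda/(2\eta)}.$$
Since $\lambda\ge c\log n$, there is $q<1$, independent of $n$, for which the last term is at most $1$. Then
$$\mathbb P[N_q\ge2]\le\frac1n+\frac{2g(q)}{\varepsilon n}\longrightarrow0.$$
So $L_1(q)\ge an$ with probability tending to one, which is a contradiction. ∎

## References

[ABS04] N. Alon, I. Benjamini and A. Stacey. Percolation on finite graphs and isoperimetric inequalities. *Ann. Probab.* 32, 2004.

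[AKN87] M. Aizenman, H. Kesten and C. M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111, 1987.

[BT17] I. Benjamini and V. Tassion. Homogenization via sprinkling. *Ann. Inst. Henri Poincaré Probab. Stat.* 53, 2017.

[CS93] T. Coulhon and L. Saloff-Coste. Isopérimétrie pour les groupes et les variétés. *Rev. Mat. Iberoam.* 9, 1993.

[DERST26] S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov and V. Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

[DGRSY20] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo and A. Yadin. Existence of phase transition for percolation using the Gaussian free field. *Duke Math. J.* 169, 2020.

[DKT19] H. Duminil-Copin, G. Kozma and V. Tassion. Upper bounds on the percolation correlation length. arXiv:1902.03207, 2019.

[DM11] M. DeVos and B. Mohar. Small separations in vertex-transitive graphs. arXiv preprint, 2011.

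[Eas24] P. Easo. Sharpness and locality for percolation on finite transitive graphs. arXiv preprint, 2024.

[EH23] P. Easo and T. Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.

[EH24] P. Easo and T. Hutchcroft. Supercritical percolation on finite transitive graphs I: uniqueness of the giant component. *Duke Math. J.* 173, 2024.

[GM90] G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* 430, 1990.

[HST26] I. Hartarsky, F. Severo and A. Teixeira. Weighted isoperimetry implies percolation. arXiv:2609.07768, 2026.

[HT21] T. Hutchcroft and M. Tointon. Non-triviality of the phase transition for percolation on finite transitive graphs. arXiv preprint, 2021.

[Hut20] T. Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. *Ann. Probab.* 48, 2020.

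[OAI26] OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.

[Sch99] R. H. Schonmann. Stability of infinite clusters in supercritical percolation. *Probab. Theory Related Fields* 113, 1999.

[Tal94] M. Talagrand. On Russo's approximate zero-one law. *Ann. Probab.* 22, 1994.

[TT21] R. Tessera and M. Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth. *Combinatorica* 41, 2021.
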